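\documentclass[11pt,letterpaper,twoside]{amsart}

\usepackage[margin=3.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\I}{i}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\len}{length}
\newcommand{\emul}{\stackrel{{}_\ast}{\asymp}}
\newcommand{\lmul}{\stackrel{{}_\ast}{\prec}}
\newcommand{\gmul}{\stackrel{{}_\ast}{\succ}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\RR}{\mathbf{R}}
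\newcommand{\ep}{\epsilon}
\newcommand{\dth}{d_{\mathrm{Th}}}
\newcommand{\dT}{d_{\mathcal{T}}}
\newcommand{\tX}{\widetilde X}
\newcommand{\tY}{\widetilde Y}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\tN}{\widetilde N}
\newcommand{\tlambda}{\widetilde\lambda}
\newcommand{\talpha}{\widetilde\alpha}
\newcommand{\tgamma}{\widetilde\gamma}
\newcommand{\balpha}{\overline\alpha}
\newcommand{\bbeta}{\overline\beta}

\begin{document}

\title[Fellow traveling and rigidity]{The Thurston metric: fellow traveling and quasi-isometric rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two geodesics in the Thurston metric on Teichm\"uller space that end at the same point stay uniformly close for as long as their shadows to the curve graph do. No assumption is made on thickness, on subsurface projections or on the stretched laminations. In fact, once a Thurston geodesic has moved a definite distance in the curve graph, it stays uniformly close to a single explicit stretch path. Before that time, two geodesics with the same endpoints can differ only in subsurfaces of bounded boundary length that the stretched lamination does not cross. We also show that a change of Fenchel--Nielsen lengths gives a quasi-isometry from the symmetrized Thurston metric to the Teichm\"uller metric, and we deduce that the Thurston metric is quasi-isometrically rigid.
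\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be an oriented surface of genus $g$ with $b$ punctures and complexity $\xi(S)=3g-3+b\ge 2$. Let $\dth$ be Thurston's asymmetric metric on the Teichm\"uller space $\T(S)$. The papers \cite{LRT1,LRT2,DLRT,LMRT} seek a coarse description of this metric and of its geodesics, modeled on the one known for the Teichm\"uller metric $\dT$. The basic obstacle is that Thurston geodesics are not unique, even coarsely. The thin parts of $\T(S)$ resemble products with the sup metric \cite{CR}, and while one factor is traversed at full speed the others may wander. In this way Lenzhen, Rafi and Tao \cite{LRT2} produced geodesics with common endpoints that get arbitrarily far apart. A long geodesic can pass through many product regions, and one might expect the same freedom in each of them.

We show that this freedom exists only at the beginning of a geodesic. Closeness will be measured in the symmetrized metric
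\[
  d_L(X,Y)=\max\big\{\dth(X,Y),\,\dth(Y,X)\big\},
\]
also called the length spectrum metric. We write $d_S(X,Y)$ for the distance in the curve graph $\calC(S)$ between shortest curves on $X$ and on $Y$, and
\[
  (X|X')_Y=\tfrac12\big(d_S(X,Y)+d_S(X',Y)-d_S(X,X')\big)
\]
for the associated Gromov product. Geodesics are parametrized by arc length, and the points of geodesics $\g$ and $\g'$ are denoted by $X_t$ and $X'_t$.

\begin{theorem}[Fellow traveling]\label{Thm:Main}
There are constants $K$ and $C$, depending only on $S$, with the following property. Let $\g\colon[a,0]\to\T(S)$ and $\g'\colon[a',0]\to\T(S)$ be Thurston geodesics that end at the same point $Y$. If $t\in[a,0]$ and
\[
  d_S(X_t,Y)\le (X_a|X'_{a'})_Y-K,
\]
then $t\ge a'$ and $d_L(X_t,X'_t)\le C$.
\end{theorem}

Up to the value of $K$, the hypothesis is also necessary, because nearby points have nearby shadows. The corresponding statement for the Teichm\"uller metric is false: two rays directed by mutually singular measures on one filling lamination have asymptotic shadows, and yet they diverge \cite{LM}. Theorem~\ref{Thm:General} is a version in which the two terminal points may differ.

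Theorem~\ref{Thm:Main} comes from an explicit model for an arbitrary geodesic.

\begin{theorem}\label{Thm:Model}
There are constants $K$ and $C$, depending only on $S$, with the following property. Let $\g\colon[a,0]\to\T(S)$ be a Thurston geodesic. Choose any complete lamination containing a shortest curve of $X_a$, and let $Z_t$ be the stretch path along it with $Z_0=X_0$. Then $d_L(X_t,Z_t)\le C$ whenever $d_S(X_a,X_t)\ge K$.
\end{theorem}

The lamination can be chosen with finitely many leaves. Thus, past an initial segment with bounded shadow, $X_t$ is obtained from $X_0$, up to bounded error, by multiplying finitely many shear coordinates by $e^t$. For example, it follows from \cite{BBFS} that on this part of $\g$ the length of every curve is uniformly comparable to a convex function of $e^t$.

The next theorem applies at all times, including the initial segment. Here $\lambda_\g$ is the maximally stretched lamination of $\g$.

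\begin{theorem}\label{Thm:Envelope}
There is a constant $C$, depending only on $S$, with the following property. Let $\g,\g'\colon[a,0]\to\T(S)$ be Thurston geodesics with the same endpoints. For every $t\in[a,0]$ there is a possibly empty multicurve $\sigma$ such that:
\begin{enumerate}
  \item $\sigma$ does not cross $\lambda_\g$, and has length at most $C$ on both $X_t$ and $X'_t$.
  \item If a component $V$ of $S\smallsetminus\sigma$ contains a leaf of $\lambda_\g$, then the lengths on $X_t$ and $X'_t$ of every curve in $V$ agree up to a factor of $C$.
\end{enumerate}
In particular, if $\lambda_\g$ is filling, then $d_L(X_t,X'_t)\le\log C$ for all $t$.
\end{theorem}

The closest earlier work is that of Lenzhen, Modami, Rafi and Tao \cite{LMRT}. They proved that $\g$ does not backtrack in the curve graph of a non-annular subsurface that intersects $\lambda_\g$, and they identified product regions as the essential source of non-uniqueness. Their theorem fixes the route taken in each such subsurface. It does not compare the times at which two geodesics travel that route, so it does not bound the distance between them. Under their hypothesis that $\lambda_\g$ is nearly filling, with a large enough threshold, we obtain such a bound at all times (Corollary~\ref{Cor:Nearly}). Uniform fellow traveling was previously known for thick endpoints with bounded combinatorics \cite{LRT1}, and for common endpoints when $\xi(S)=1$, by Bar-Natan \cite{BN}. The shape of the union of all geodesics between two points is described in \cite{DLRT,PW}. For Teichm\"uller geodesics with nearby thick endpoints, fellow traveling is due to Rafi \cite{Raf2}.

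Our second subject is the large-scale geometry of the metric itself. Choi and Rafi \cite{CR} showed that the identity map is not a quasi-isometry between $d_L$ and $\dT$. A different map is.

\begin{theorem}\label{Thm:QI}
There are a constant $C$ and a map $X\mapsto X^*$ from $\T(S)$ to itself such that, for all $X$ and $Y$,
\[
  2\dT(X^*,Y^*)-C\le \dth(X,Y)+\dth(Y,X)
  \quad\text{and}\quad
  \dth(X,Y)\le 2\dT(X^*,Y^*)+C.
\]
This map is a quasi-isometry from $(\T(S),d_L)$ to $(\T(S),\dT)$, and it commutes with the extended mapping class group up to a uniformly bounded error.
\end{theorem}

Hence the distance formula of \cite{Raf1} and the rank theorems of \cite{EMR1,Bow} transfer to $d_L$. Combining Theorem~\ref{Thm:QI} with the rigidity of the Teichm\"uller metric, due to Eskin--Masur--Rafi \cite{EMR2} and Bowditch \cite{Bow}, we obtain:

\begin{theorem}[Rigidity]\label{Thm:Rigid}
Assume that $S$ is not the twice-punctured torus. For every $K\ge1$ there is $C$ with the following property. If $F\colon\T(S)\to\T(S)$ satisfies
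\[
  \tfrac1K\,\dth(X,Y)-K\le\dth\big(F(X),F(Y)\big)\le K\,\dth(X,Y)+K
\]
for all $X$ and $Y$, then there is an extended mapping class $\phi$ with $d_L(F(X),\phi X)\le C$ for all $X$. The same is true if the hypothesis is made for $d_L$ in place of $\dth$.
\end{theorem}

The main tool for Theorems~\ref{Thm:Main}--\ref{Thm:Envelope} is a way to recover the domain of a stretch map from its target. Suppose an $L$--Lipschitz map $X\to Y$ stretches a lamination $\lambda$ by $L$. Leaves that are $\eta$--close on $X$ become roughly $\eta^L$--close on $Y$. This is a form of the principle from \cite{LRT2} that horizontal curves stay horizontal. We prove the converse for two sides of a complementary region, by an area argument (Lemma~\ref{Lem:Backward}). Summing over the gaps of a transversal then shows that $Y$, $\lambda$ and $L$ determine the geometry of $X$ near $\lambda$, up to an error independent of $L$. To compare geodesics that stretch different laminations, we interpolate between them by stretch paths indexed by a path in $\calC(S)$. Theorems~\ref{Thm:QI} and~\ref{Thm:Rigid} are proved independently, in Section~\ref{Sec:QI}.

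\subsection*{Notations}

A constant is \emph{universal} if it depends on $S$ alone. We write $x\lmul y$ if $x\le Cy$ for a universal $C$, and $x\emul y$ if also $y\lmul x$. We set $\Log x=\max\{1,\log x\}$. The following constants keep their meaning throughout.
\begin{itemize}
  \item $\ep_B\ge1$ = the Bers constant
  \item $A(M)$ = Lemma~\ref{Lem:Backward}
  \item $R(M)$ = Corollary~\ref{Cor:Compare}
  \item $r_0$, $M_0$ = Lemma~\ref{Lem:Carried}
\end{itemize}

\section{Background}

\subsection{Curves and laminations}

Points of $\T(S)$ are complete hyperbolic metrics of area $2\pi|\chi(S)|$. A \emph{curve} is an essential, non-peripheral simple closed curve, which we identify with its geodesic representative. A \emph{lamination} is a non-empty compact geodesic lamination. The one exception is that a \emph{complete} lamination, meaning one whose complementary regions are ideal triangles, may have leaves going into the cusps. Every lamination is contained in a complete one. A curve \emph{crosses} $\lambda$ if it intersects a leaf transversely, and it \emph{meets} $\lambda$ if it crosses $\lambda$ or is a leaf. A lamination is \emph{filling} if every curve crosses it. We write $N_\ep(\lambda)$ for the $\ep$--neighborhood of $\lambda$.

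Maps between points of $\T(S)$ are homotopic to the identity, and we use the same letter for their equivariant lifts. The circles at infinity of the universal covers are equivariantly identified. So a leaf $l$ of the preimage $\tlambda$ of $\lambda$ has a realization $l_X$ in every $\tX\cong\HH$, which depends continuously on $l$. The frontier of a component $P$ of $\tX\smallsetminus\tlambda$ is a locally finite union of leaves, the \emph{sides} of $P$. Two distinct sides of one component are \emph{adjacent}. Adjacency and separation of leaves do not depend on $X$. A geodesic segment transverse to $\tlambda$ intersects it in a set of length zero \cite{BS}.

\subsection{Thurston metric}

The distance $\dth(X,Y)$ is the logarithm of the least Lipschitz constant of a map $X\to Y$. We say that $f\colon X\to Y$ \emph{stretches $\lambda$ by $L$} if it is $L$--Lipschitz and maps each leaf $l_X$ to $l_Y$, multiplying arc length by $L$.

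\begin{theorem}[Thurston {\cite[\S4, \S8]{Thu}}]\label{Thm:Thurston}\leavevmode
\begin{enumerate}
  \item $e^{\dth(X,Y)}=\sup_\gamma \ell_Y(\gamma)/\ell_X(\gamma)$, where $\gamma$ ranges over all curves.
  \item A non-constant geodesic segment $\g$ has a lamination $\lambda_\g$, determined by its endpoints, such that for all $s\le t$ some map $X_s\to X_t$ stretches $\lambda_\g$ by $e^{t-s}$.
  \item Given $Y$ and a complete lamination $\lambda$, there is a path $(Z_t)_{t\in\RR}$ with $Z_0=Y$, the \emph{stretch path} along $\lambda$, such that for all $s\le t$ some map $Z_s\to Z_t$ stretches $\lambda$ by $e^{t-s}$.
\end{enumerate}
\end{theorem}

\subsection{Shadow map}

The \emph{shadow} of $X$ is a shortest curve on $X$, and $d_S(X,\cdot)$ is the distance from it in $\calC(S)$. By the collar lemma, $d_S(X,\gamma)$ is bounded in terms of $\ell_X(\gamma)$. Hence $d_S(X,Y)$ is bounded in terms of $\dth(X,Y)$. The graph $\calC(S)$ is Gromov hyperbolic \cite{MM}, and shadows of Thurston geodesics are uniform reparametrized quasi-geodesics \cite{LRT2}. We use these results in the following form.

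\begin{theorem}[\cite{MM,LRT2}]\label{Thm:Shadow}
There is a universal $D_0$ such that the shadow of a Thurston geodesic segment lies within Hausdorff distance $D_0$ of any geodesic in $\calC(S)$ with the same endpoints, and such that for $r\le s\le t$,
\[
  d_S(X_r,X_s)+d_S(X_s,X_t)\le d_S(X_r,X_t)+D_0 .
\]
\end{theorem}

\subsection{Short markings}

This subsection is needed only in Section~\ref{Sec:QI}. A \emph{short marking} $\mu_X$ consists of a pants decomposition, chosen greedily by length, and for each pants curve $\alpha$ a shortest curve $\balpha$ that intersects $\alpha$ minimally and misses the other pants curves. We call $\alpha$ and $\balpha$ \emph{dual} and set $\overline{\balpha}=\alpha$. A pants curve $\alpha$ of $\mu_X$ has length at most $\ep_B$, and (see \cite{Mas} and \cite[\S3]{LRT1})
\begin{equation}\label{Eqn:Dual}
  \ell_X(\balpha)\emul\Log\frac1{\ell_X(\alpha)},\qquad
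  \Ext_X(\alpha)\emul\ell_X(\alpha),\qquad
  \Ext_X(\balpha)\emul\frac1{\ell_X(\alpha)},
\end{equation}
where $\Ext$ is extremal length. We recall Kerckhoff's formula \cite{Ker} and Minsky's inequality \cite{Min1}:
\begin{equation}\label{Eqn:KM}
  e^{2\dT(X,Y)}=\sup_\gamma\frac{\Ext_Y(\gamma)}{\Ext_X(\gamma)},
  \qquad
  \I(\beta,\gamma)^2\le\Ext_X(\beta)\Ext_X(\gamma).
\end{equation}

\begin{theorem}[{\cite[Proposition 3.1 and Theorem E]{LRT1}}]\label{Thm:Marking}
For all $X,Y\in\T(S)$ and every curve $\gamma$,
\[
  \ell_X(\gamma)\emul\sum_{\alpha\in\mu_X}\I(\gamma,\alpha)\,\ell_X(\balpha),
  \qquad
  \Ext_X(\gamma)\emul\sum_{\alpha\in\mu_X}\I(\gamma,\alpha)^2\Ext_X(\balpha),
\]
and $e^{\dth(X,Y)}\emul\max_{\alpha\in\mu_X}\ell_Y(\alpha)/\ell_X(\alpha)$.
\end{theorem}

\section{Tools from hyperbolic geometry}

For a point $p$ and a geodesic $m$ in $\HH$, set $\psi(p,m)=\sinh d(p,m)$. A subscript on $\psi$ indicates the surface whose universal cover is meant.

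\begin{lemma}\label{Lem:Psi}
Let $l$ and $m$ be geodesics in $\HH$.
\begin{enumerate}
  \item If $p_-,p,p_+$ lie on $l$ in this order, then
  \[
    \psi(p,m)\le e^{-d(p,p_-)}\psi(p_-,m)+e^{-d(p,p_+)}\psi(p_+,m).
  \]
  \item If $l$ and $m$ are disjoint and $p,q\in l$, then $\psi(q,m)\le e^{d(p,q)}\psi(p,m)$.
  \item If $l,m,m'$ bound three disjoint half-planes, then no point of $l$ is within distance $1/2$ of both $m$ and $m'$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the hyperboloid model, the hyperbolic sine of the signed distance to $m$ is a linear function. Along $l$ it therefore has the form $y(s)=c_1e^s+c_2e^{-s}$. For $s_-<s<s_+$,
\[
  y(s)=\frac{\sinh(s_+-s)\,y(s_-)+\sinh(s-s_-)\,y(s_+)}{\sinh(s_+-s_-)},
\]
and (1) follows because $\sinh x\le e^{-x'}\sinh(x+x')$ for $x,x'\ge0$. If $y$ has no zero, then $c_1c_2\ge0$, which gives (2). In (3), the three half-planes would subtend the angle $\pi$ and two angles greater than $\pi/2$, which is impossible.
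\end{proof}

The next lemma says that, up to a multicurve of bounded length, a thin neighborhood of a lamination carries every curve efficiently.

\begin{lemma}\label{Lem:Push}
For every $\ep>0$ there is $C$ with the following property. Let $\lambda$ be a lamination on $X$. Then there is a possibly empty multicurve $B$ such that:
\begin{enumerate}
  \item $B$ does not cross $\lambda$, and is represented by loops in $N_\ep(\lambda)$ of total length at most $C$.
  \item Every curve $\gamma$ that meets $\lambda$ and does not cross $B$ is homotopic to a loop in $N_\ep(\lambda)$ of length at most $C\,\ell_X(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth $2$--Lipschitz function $\varphi$ on $X$ that differs from $d(\cdot,\lambda)$ by less than $\ep/8$. By the coarea formula and Sard's theorem, it has a regular value $s\in(\ep/4,\ep/2)$ whose level set has length at most $C_0=16\pi|\chi(S)|/\ep$. The compact surface $N=\{\varphi\le s\}$ contains $\lambda$ in its interior and lies in $N_{3\ep/4}(\lambda)$. Let $B$ consist of the curves represented by components of $\partial N$. Then (1) holds.

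Statement (2) is clear if $\gamma$ is a leaf, so assume that $\gamma$ crosses $\lambda$. Then every loop homotopic to $\gamma$ intersects $\lambda$. Since $\gamma$ can be homotoped off $\partial N$, it is homotopic into $N$, but not into $\partial N$. Hence a deck transformation representing $\gamma$, with axis $\tgamma$, preserves a component $\tN$ of the preimage of $N$. Each component of $\tX\smallsetminus\tN$ is bounded by a single component of $\partial\tN$. If $\tgamma$ missed $\tN$, then the deck transformation would preserve the boundary component separating them, and $\gamma$ would be homotopic into $\partial N$. So $\tgamma$ intersects $\tN$, and each component $e$ of $\tgamma\smallsetminus\tN$ is a bounded arc with both endpoints on one component $c$ of $\partial\tN$.

These endpoints are joined by an arc of $c$ of length at most $C_0$. This is clear if $c$ is a circle. If $c$ is a line, let $\phi$ generate its stabilizer. The arcs $e$ and $\phi e$ lie on the same side of $c$, and they are disjoint because $\gamma$ is simple. So their endpoints are not linked, and the endpoints of $e$ are at most one period apart.

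Now replace, equivariantly, every arc $e$ that leaves $N_\ep(\tlambda)$ by this arc of $c$. Each replaced arc has length at least $\ep/2$. The resulting loop lies in $N_\ep(\lambda)$ and has length at most $(1+2C_0/\ep)\,\ell_X(\gamma)$.
\end{proof}

\begin{lemma}\label{Lem:Dense}
Let $\sigma$ be a possibly empty multicurve that does not cross $\lambda$, and let $V$ be a component of $S\smallsetminus\sigma$ containing a leaf of $\lambda$. If $\ell_Z(\gamma)\le C\,\ell_X(\gamma)$ for all curves $\gamma$ in $V$ that meet $\lambda$, then the same holds for all curves in $V$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a curve in $V$ that does not meet $\lambda$, and choose a curve $\beta$ that fills $V$ together with $\gamma$. No component of $V\smallsetminus(\beta\cup\gamma)$ contains a leaf, so $\beta$ crosses $\lambda$. Its images under the powers of the Dehn twist about $\gamma$ also cross $\lambda$. They converge projectively to $\gamma$, and $\ell_Z/\ell_X$ is continuous on projective measured laminations.
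\end{proof}

We will also need to replace a lamination by a nearby curve of bounded complexity. Similar surgeries appear in \cite[\S5]{LRT2}.

\begin{definition}[Carried]
A curve $\alpha$ is \emph{$r$--carried} by $\lambda$ on $X$ if the closed geodesic $\alpha$ is a union of at most two immersed geodesic segments, each of which, when lifted to $\tX$ and prolonged by $r$ at both ends, lies within distance $1$ of a single leaf of $\tlambda$.
\end{definition}

\begin{lemma}\label{Lem:Close}
For every $r>0$ there is $n$ with the following property. If a shortest curve $\gamma$ on $X$ crosses a minimal lamination $\lambda$, then some curve $\alpha$ with $\I(\alpha,\gamma)\le n$ is $r$--carried by $\lambda$ on $X$.
\end{lemma}

\begin{proof}
Let $\delta>0$ be small. Cut $\gamma$ into $k=\lceil\ep_B/\delta\rceil+1$ arcs of length at most $\delta$, and set $n=2k+1$. If $\lambda$ is a curve with $\I(\lambda,\gamma)\le n$, take $\alpha=\lambda$. Otherwise some embedded leaf segment crosses $\gamma$ exactly $n$ times, so it crosses one of the arcs, say $J$, at least three times. Three successive crossings of $J$ bound two leaf segments $\omega_1,\omega_2$ whose interiors miss $J$. By the collar lemma their lengths have a universal lower bound.

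If the two ends of some $\omega_i$ lie on opposite sides of $J$, close it up along $J$. If not, both ends of $\omega_1$ lie on one side of $J$ and both ends of $\omega_2$ lie on the other. In that case, thicken $J$ to a thin rectangle, and join the ends of $\omega_1$ to those of $\omega_2$ by two disjoint arcs across it. Either way we obtain a simple loop $\alpha$ that crosses $\gamma$ at most $n$ times.

Disjoint geodesics that cross $J$ in the same direction have $O(\delta)$--close unit tangent vectors there, whatever the angle of crossing. Indeed, if $J$ lifts to the imaginary axis, then they lift to nested semicircles, whose corresponding endpoints differ by factors of at most $e^{2\delta}$. So $\alpha$ is a closed pseudo-orbit of the geodesic flow with at most two jumps, each of size $O(\delta)$. By the Anosov closing lemma, it is homotopic to a closed geodesic made of at most two segments, each $O(\delta)$--close to one of the $\omega_i$ in the unit tangent bundle. Thus $\alpha$ is a curve, and it is $r$--carried once $e^r\delta$ is small enough.
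\end{proof}

\section{A notion of being stretched}

In this section we show that a map which stretches $\lambda$ by $L$ remembers the geometry of its domain near $\lambda$. We will need this also for maps that stretch $\lambda$ only approximately.

\subsection{Expanding and tight maps}

Let $f\colon\tX\to\tY$ be equivariant and let $\lambda$ be a lamination. For $p$ on a leaf $l_X$ of $\tlambda$, let $u_f(p)$ be the point of $l_Y$ closest to $f(p)$. After orienting $l$, we identify $l_X$ and $l_Y$ with $\RR$ by orientation-preserving isometries. Set $|\lambda|_X=\ell_X(\lambda)$ if $\lambda$ is a single curve, and $|\lambda|_X=\infty$ otherwise.

\begin{definition}[Expanding and tight]\label{Def:Tight}
Let $L,M\ge1$. The map $f$ is \emph{$(L,M)$--expanding} along $\lambda$ if it is $ML$--Lipschitz and, for all $p\le q$ on a leaf,
\begin{itemize}
  \item[(E1)] $d\big(f(p),u_f(p)\big)\le ML$;
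  \item[(E2)] $u_f(q)-u_f(p)\ge L(q-p)/M-ML$;
  \item[(E3)] $u_f(q)-u_f(p)\ge L(q-p)-ML$, provided that $q-p\le|\lambda|_X$.
\end{itemize}
If $f$ is moreover $L$--Lipschitz, we call it \emph{$(L,M)$--tight} along $\lambda$.
\end{definition}

A map that stretches $\lambda$ by $L$ is $(L,M)$--tight along every sublamination of $\lambda$, for every $M\ge1$. No constant below depends on $L$.

\begin{remark}\label{Rem:Morse}
The rescaled planes $(\tY,d/L)$, $L\ge1$, are uniformly Gromov hyperbolic. If $f$ maps the leaves to uniform quasi-geodesics in $(\tY,d/L)$, then (E1) and (E2) hold for a uniform $M$, by the Morse lemma. Given (E1) and (E2), for $p\le q$ and $c\ge0$ we have
\begin{equation}\label{Eqn:Sign}
  d\big(f(p),f(q)\big)\ge L(q-p-c)
  \quad\Longrightarrow\quad
  u_f(q)-u_f(p)\ge L(q-p-c-4M).
\end{equation}
Indeed, (E1) gives $|u_f(q)-u_f(p)|\ge L(q-p-c-2M)$. If $u_f(q)-u_f(p)$ is negative, then it is at least $-ML$ by (E2). In that case $q-p\le c+3M$, and the conclusion again holds.
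\end{remark}

\subsection{The width of a gap}

\begin{lemma}\label{Lem:Forward}
Let $f\colon\tX\to\tY$ be $(L,M)$--expanding along $\lambda$. Let $l\ne m$ be leaves of $\tlambda$ and let $p\in l_X$. If $\eta=\psi_X(p,m)\le e^{-M}$, then
\[
  \psi_Y\big(u_f(p),m\big)\le\big(e^{4M}\eta\big)^L .
\]
\end{lemma}

\begin{proof}
Set $r=\log(1/\eta)\ge M$. If $\lambda$ is a curve of length $\ell$, the collar lemma gives $\eta\ge1/\sinh(\ell/2)\ge e^{-\ell}$. So $r\le|\lambda|_X$ in all cases. By Lemma~\ref{Lem:Psi}(2), the points $p\pm r$ are within distance $1$ of $m_X$. By (E1), the points $u_f(p\pm r)$ are within $3ML$ of $m_Y$. By (E3), they lie on opposite sides of $u_f(p)$, at distance at least $L(r-M)$ from it. Lemma~\ref{Lem:Psi}(1) now gives
\[
  \psi_Y\big(u_f(p),m\big)\le 2\sinh(3ML)\,e^{-L(r-M)}\le e^{4ML}\eta^L. \qedhere
\]
\end{proof}

A general Lipschitz map can bring distant geodesics close together. The following converse holds because, apart from a set of bounded length, each side of a complementary region already runs alongside another side, and there is no room for a third.

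\begin{lemma}\label{Lem:Backward}
For every $M$ there is $A=A(M)$ with the following property. Let $k\colon\tZ\to\tY$ be $(L,M)$--tight along $\lambda$. Let $l,m$ be adjacent leaves and let $z\in l_Z$. If $0<\eta\le e^{-A-1}$ and $\psi_Y(u_k(z),m)\le\eta^L$, then
\[
  \psi_Z(z,m)\le e^{A+1}\eta .
\]
\end{lemma}

\begin{proof}
Define $\delta$ by $\sinh\delta=\frac12e^{-4M}$, and choose $A$ with $A\sinh(\delta/2)>2\pi|\chi(S)|$. Let $P\subset\tZ$ be the complementary region that has $l$ and $m$ as sides. Set $r=\log(1/\eta)\ge A+1$ and $I_0=[z-r+1,\,z+r-1]\subset l_Z$. Since $u_k$ is $L$--Lipschitz on $l_Z$, Lemma~\ref{Lem:Psi}(2) gives
\begin{equation}\label{Eqn:Near}
  \psi_Y\big(u_k(x),m\big)\le e^{L(r-1)}\eta^L=e^{-L}<\tfrac12
  \qquad\text{for all }x\in I_0 .
\end{equation}

We claim that every interval $I\subset I_0$ of length $A$ contains a point within distance $\delta$ of $m_Z$. Suppose first that some $x\in I$ is within $\delta$ of a side $m'\ne l$ of $P$. Lemma~\ref{Lem:Forward} gives $\psi_Y(u_k(x),m')\le1/2$. Then $m'=m$, by \eqref{Eqn:Near} and Lemma~\ref{Lem:Psi}(3), and the claim holds.

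So suppose that no side of $P$ other than $l$ comes within $\delta$ of $I$. Let $Q$ be the union of the open segments of length $\delta/2$ that leave $I$ perpendicularly toward $P$. Then $Q\subset P$, and $Q$ has area $A\sinh(\delta/2)$, which exceeds the area of $Z$. Hence there are $y\in Q$ and a deck transformation $\phi\ne1$ with $\phi y\in Q$. It follows that $\phi P=P$. The side $\phi l$ of $P$ comes within $\delta/2$ of $\phi y$, and so within $\delta$ of $I$. Therefore $\phi l=l$. As $\phi$ maps the foot of $y$ in $I$ to the foot of $\phi y$, it translates $l_Z$ by at most $A\le r-1$. Thus $\phi^{-1}z\in I_0$. By \eqref{Eqn:Near} and equivariance, $u_k(z)$ is within $1/2$ of both $m_Y$ and $\phi m_Y$. But $l$, $m$ and $\phi m$ are three distinct sides of $P$, and this contradicts Lemma~\ref{Lem:Psi}(3). The claim is proved.

Apply the claim at the two ends of $I_0$. We obtain a point on each side of $z$, at distance at least $r-1-A$ from $z$, that is within $\delta$ of $m_Z$. By Lemma~\ref{Lem:Psi}(1),
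\[
  \psi_Z(z,m)\le2\sinh(\delta)\,e^{-(r-1-A)}\le e^{A+1}\eta. \qedhere
\]
\end{proof}

\subsection{Comparing two domains}

\begin{proposition}\label{Prop:Compare}
For every $M$ there are $\ep>0$ and $C$ with the following property. Suppose that $f\colon\tX\to\tY$ is $(L,M)$--expanding along $\lambda$ and that $k\colon\tZ\to\tY$ is $(L,M)$--tight along $\lambda$. If a curve $\gamma$ is represented by a loop $c$ in $N_\ep(\lambda)\subset X$, then $\ell_Z(\gamma)\le C\len_X(c)$.
\end{proposition}

\begin{proof}
By (E2), $u_k$ maps each $l_Z$ onto $l_Y$. So we can choose an equivariant map $h\colon\tlambda_X\to\tlambda_Z$, not necessarily continuous, that sends each $l_X$ into $l_Z$ and satisfies $u_k\circ h=u_f$. By (E1), each of $u_f$ and $u_k$ sends points at distance at most $1$ to points at distance at most $3ML$. Suppose that $d(p,q)\le1$, and that $z'$ is a point on the leaf of $h(q)$. If $d(z',h(p))\le1$, then $u_k(z')$ and $u_k(h(q))$ are at most $6ML$ apart. So (E2) gives
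\begin{equation}\label{Eqn:Sync}
  d\big(z',h(p)\big)\le1\quad\Longrightarrow\quad d\big(z',h(q)\big)\le C_1:=7M^2 .
\end{equation}
We will show that, if $\ep$ is small enough in terms of $M$, then
\begin{equation}\label{Eqn:Coarse}
  d(p,q)\le3\ep\quad\Longrightarrow\quad d\big(h(p),h(q)\big)\le C_1+1 .
\end{equation}
By \eqref{Eqn:Sync}, it suffices to show that the leaf of $h(q)$ comes within distance $1$ of $z=h(p)$. We may assume that $p$ and $q$ lie on different leaves.

The leaves $m$ that intersect $[p,q]$ form a compact set, ordered by their points of intersection $p_m$. The function $\rho(m)=d(z,m_Z)$ is continuous on this set and vanishes on the first leaf. Suppose that $m<m'$ are consecutive, and hence adjacent, and that $z'\in m_Z$ is within distance $1$ of $z$. By \eqref{Eqn:Sync}, Lemma~\ref{Lem:Psi}(2), and Lemmas~\ref{Lem:Forward} and~\ref{Lem:Backward}, for small $\ep$ we have
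\begin{equation}\label{Eqn:Gap}
\begin{split}
  \psi_Z(z',m')&\le e^{C_1}\psi_Z\big(h(p_m),m'\big)\\
  &\le e^{C_1+A+1+4M}\,\psi_X(p_m,m')\le C_2\,d(p_m,p_{m'}),
\end{split}
\end{equation}
where $C_2$ depends only on $M$. We also require that $18C_2\ep\le1$.

Let $n$ be the last leaf with $\rho(n)\le1$, and let $J$ be the perpendicular from $z$ to $n_Z$. A leaf that crosses the interior of $J$ separates the first leaf from $n$, so it intersects $[p,q]$. No leaf crosses $n_Z$. By the formula for the angle of parallelism, every leaf that intersects $J$ therefore does so at an angle $\theta$ with $\sin\theta\ge1/\cosh1>1/2$. Consider a component of $J\smallsetminus\tlambda$. It runs from a point $z'$ on some leaf $m$ to the next leaf $m'$. By the sine rule and \eqref{Eqn:Gap}, its length is at most
\[
  2\psi_Z(z',m')\le2C_2\,d(p_m,p_{m'}).
\]
Different components give non-overlapping subsegments of $[p,q]$, and $J\cap\tlambda$ has length zero. Summing, we get $\rho(n)\le6C_2\ep\le1/3$.

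If $n$ had an immediate successor $n'$, then \eqref{Eqn:Gap} would give $\rho(n')\le1/3+3C_2\ep<1$. If $n$ were a limit of later leaves, then one of them would have $\rho<1$ by continuity. Both contradict the choice of $n$. So $n$ is the leaf of $q$, and \eqref{Eqn:Coarse} is proved.

Finally, let $\phi$ be a deck transformation representing $\gamma$. Following a lift of $c$ for $j$ periods, we find $p\in\tlambda_X$ and a chain in $\tlambda_X$ from $p$ to $\phi^jp$ that has at most $j\len_X(c)/\ep+1$ steps, each of size at most $3\ep$. By \eqref{Eqn:Coarse},
\[
  j\,\ell_Z(\gamma)\le d\big(h(p),\phi^jh(p)\big)\le(C_1+1)\big(j\len_X(c)/\ep+1\big).
\]
Divide by $j$ and let $j\to\infty$.
\end{proof}

\begin{corollary}\label{Cor:Compare}
For every $M$ there is $R=R(M)$ such that, under the hypotheses of Proposition~\ref{Prop:Compare}, the following statements hold.
\begin{enumerate}
  \item There is a multicurve $B$ that does not cross $\lambda$ and has total length at most $R$ on both $X$ and $Z$, such that $\ell_Z(\gamma)\le R\,\ell_X(\gamma)$ for every curve $\gamma$ that meets $\lambda$ and does not cross $B$.
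  \item If every curve of length at most $R$ on $X$ crosses $\lambda$, then $\dth(X,Z)\le\log R$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first statement is Proposition~\ref{Prop:Compare} combined with Lemma~\ref{Lem:Push}. In the second, $B$ must be empty, and we apply Lemma~\ref{Lem:Dense} and Theorem~\ref{Thm:Thurston}(1).
\end{proof}

\subsection{Carried curves}

Curves carried by a stretched lamination are the main source of tight maps.

\begin{lemma}\label{Lem:Carried}
There are universal constants $r_0$ and $M_0$ with the following property. Suppose that $f\colon X\to Y$ stretches $\lambda$ by $L\ge1$, and that $\alpha$ is $r$--carried by $\lambda$ on $X$, with $r\ge r_0$. Then $f$ is $(L,M_0)$--tight along $\alpha$, and $\alpha$ is $(r-r_0)$--carried by $\lambda$ on $Y$.
\end{lemma}

\begin{proof}
Let $\talpha$ be a lift of $\alpha$. If $[p,q]\subset\talpha_X$ lies within distance $1$ of a leaf of $\tlambda$, then
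\begin{equation}\label{Eqn:Local}
  L(q-p-4)\le d\big(f(p),f(q)\big)\le L(q-p).
\end{equation}
This applies to every segment of length at most $r_0$. If $r_0$ is large enough, the local-to-global principle \cite[Chapter 3]{CDP} shows that $f|_{\talpha}$ is a uniform quasi-geodesic in $(\tY,d/L)$. By Remark~\ref{Rem:Morse}, conditions (E1) and (E2) hold along $\alpha$ with a universal constant $M_1$, which does not change if $r_0$ is increased. Set $M_2=4+4M_1$. By \eqref{Eqn:Sign},
\begin{equation}\label{Eqn:Piece}
  u_f(q)-u_f(p)\ge L(q-p-M_2)
\end{equation}
whenever \eqref{Eqn:Local} holds. The endpoints of the segments that cover $\alpha$ cut any arc of $\talpha_X$ of length at most $\ell_X(\alpha)$ into at most five pieces, and each piece satisfies \eqref{Eqn:Piece}. Adding these inequalities gives (E3) with $M_0=5M_2$.

Now let $[p,q]\subset\talpha_X$ be a lift of one of the covering segments, and let $l$ be the leaf of $\tlambda$ that $[p-r,q+r]$ follows. The points $u_f(p-r)$ and $u_f(q+r)$ of $\talpha_Y$ are within $(M_1+1)L$ of $l_Y$. By Lemma~\ref{Lem:Psi}(1), a point between them that is at least $(M_1+1)L$ from both lies within distance $1$ of $l_Y$. By \eqref{Eqn:Piece}, the two points lie on opposite sides of the segment $u_f([p,q])$, at distance at least $L(r-M_2)$ from it. Take $r_0\ge M_1+M_2+1$. Then $u_f([p,q])$, prolonged by $r-r_0$ at both ends, lies within distance $1$ of $l_Y$. Since $u_f$ is equivariant and onto $\talpha_Y$, these segments cover $\alpha$ on $Y$.
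\end{proof}

\section{Fellow traveling}

\subsection{Geodesics with the same endpoints}

\begin{proof}[Proof of Theorem~\ref{Thm:Envelope}]
Let $\lambda=\lambda_\g=\lambda_{\g'}$. Both $X_t$ and $X'_t$ admit maps to $X_0$ that stretch $\lambda$ by $e^{-t}$. Apply Corollary~\ref{Cor:Compare}(1), with $M=1$, to the pairs $(X_t,X'_t)$ and $(X'_t,X_t)$, and call the resulting multicurves $B$ and $B'$. Let $F$ be the possibly disconnected subsurface that they fill. That is, $F$ is a thin neighborhood of the geodesics $B\cup B'$, together with all complementary disks and once-punctured disks. Its isotopy class does not depend on the metric. Let $\sigma$ be the multicurve given by $\partial F$. On each of $X_t$ and $X'_t$, the length of $\sigma$ is at most twice that of $B\cup B'$, and hence at most $4R$.

A curve of $B\cup B'$ that is a leaf of $\lambda$ crosses no other curve of $B\cup B'$, so it is the core of an annular component of $F$. All other components of $F$ are disjoint from $\lambda$. Thus $\sigma$ does not cross $\lambda$, and (1) holds.

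Let $\gamma$ be a curve in $V$ that meets $\lambda$. If $\gamma$ crossed $B\cup B'$, it would not be a leaf. It would also be homotopic into a non-annular component of $F$, so it would not cross $\lambda$ either. Hence $\gamma$ crosses neither $B$ nor $B'$, and its lengths on $X_t$ and $X'_t$ agree up to a factor of $R$. Lemma~\ref{Lem:Dense} extends this to all curves in $V$. If $\lambda$ is filling, then $\sigma$ is empty and $V=S$.
\end{proof}

\subsection{Comparison with a stretch path}

By a \emph{$\nu$--path to $Y$} we mean a stretch path $Z_t$, along any complete lamination containing $\nu$, with $Z_0=Y$. Theorem~\ref{Thm:Model} is the case $D=0$ of the following.

\begin{proposition}\label{Prop:Model}
For every $D\ge0$ there are $K$ and $C$ with the following property. Let $\g\colon[a,0]\to\T(S)$ be a Thurston geodesic ending at $Y$. Let $\beta$ be a curve with $d_S(X_a,\beta)\le D$, and let $Z_t$ be a $\beta$--path to $Y$. If $t\in[a,0]$ and either $d_S(X_a,X_t)\ge K$ or $d_S(X_a,Z_t)\ge K$, then $d_L(X_t,Z_t)\le C$.
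\end{proposition}

\begin{proof}
We may assume that $a<0$. Set $L=e^{-t}$. Let $\lambda$ be a minimal sublamination of $\lambda_\g$, and let $\gamma$ be the shadow of $X_a$. We define a lamination $\nu_0$ and a curve $\nu_1$ as follows.
\begin{itemize}
  \item If $\gamma$ does not cross $\lambda$, let $\nu_0=\lambda$ and $\nu_1=\gamma$.
  \item If $\gamma$ crosses $\lambda$, let $\nu_0=\nu_1$ be the curve given by Lemma~\ref{Lem:Close} on $X_a$, with $r=2r_0$.
\end{itemize}
In both cases $d_S(X_a,\nu_1)$ is universally bounded. Also, a map $X_t\to Y$ that stretches $\lambda$ by $L$ is $(L,M_0)$--tight along $\nu_0$. This is clear in the first case. In the second, Lemma~\ref{Lem:Carried} applied to $X_a\to X_t$ shows that $\nu_0$ is $r_0$--carried on $X_t$, and we apply the lemma again to $X_t\to Y$.

Let $\nu_1,\dots,\nu_n=\beta$ be a geodesic in $\calC(S)$, so that $n\le D+O(1)$. For $1\le j\le n$, the union $\nu_{j-1}\cup\nu_j$ is a lamination. Let $W_j$ be the point at time $t$ on a $(\nu_{j-1}\cup\nu_j)$--path to $Y$. Set $W_0=X_t$ and $W_{n+1}=Z_t$. Then, for $0\le j\le n$, both $W_j$ and $W_{j+1}$ admit maps to $Y$ that are $(L,M_0)$--tight along $\nu_j$.

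A curve that does not cross $\nu_j$ lies within $D+O(1)$ of $\gamma$ in $\calC(S)$. This is clear when $\nu_j$ is one of the curves $\nu_1,\dots,\nu_n$. For $\nu_0=\lambda$ in the first case, it holds because two curves that do not cross $\lambda$ cannot fill $S$. Let $R=R(M_0)$. There is therefore $K_1=K_1(D)$ such that, if $d_S(X_a,W)\ge K_1$, then every curve of length at most $R$ on $W$ crosses every $\nu_j$. Choose $K_2$ so that $\dth(W,W')\le\log R$ implies $d_S(W,W')\le K_2$.

Let $W,W'$ be consecutive terms of $W_0,\dots,W_{n+1}$, in either order, and suppose that $d_S(X_a,W)\ge K_1+K_2$. Corollary~\ref{Cor:Compare}(2) gives $\dth(W,W')\le\log R$. Hence
\[
  d_S(X_a,W')\ge d_S(X_a,W)-K_2\ge K_1,
\]
and the same corollary gives $\dth(W',W)\le\log R$. Now take $K\ge K_1+(n+1)K_2$. By induction, starting from whichever end of the sequence is far from $X_a$, we get $d_L(W_j,W_{j+1})\le\log R$ for all $j$. So $d_L(X_t,Z_t)\le(n+1)\log R$.
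\end{proof}

Next we let the terminal point vary. We say that $Y$ and $Y'$ are \emph{$D$--close} if some homeomorphism $Y\to Y'$ isotopic to the identity is $e^D$--bi-Lipschitz. In the thick part this amounts to a bound on $\dth(Y,Y')$.

\begin{lemma}\label{Lem:Terminal}
For every $D\ge0$ there are $K$ and $C$ with the following property. Let $\beta$ be a curve, let $Y$ and $Y'$ be $D$--close, and let $Z_t$ and $Z'_t$ be $\beta$--paths to $Y$ and $Y'$. If $t\le0$ and $d_S(Z_{t-D},\beta)\ge K$, then $\dth(Z_{t-D},Z'_t)\le C$.
\end{lemma}

\begin{proof}
Set $L=e^{-t}$. Compose a map $Z_{t-D}\to Y$ that stretches $\beta$ by $e^DL$ with the bi-Lipschitz map $Y\to Y'$. The result $f$ is $e^{2D}L$--Lipschitz, and $d(f(p),f(q))\ge L\,d(p,q)$ on each lift of $\beta$. By Remark~\ref{Rem:Morse}, $f$ is $(L,M)$--expanding along $\beta$ for some $M=M(D)$. The stretch map $Z'_t\to Y'$ is $(L,M)$--tight along $\beta$. If $K$ is large, then every curve of length at most $R(M)$ on $Z_{t-D}$ crosses $\beta$, and Corollary~\ref{Cor:Compare}(2) applies.
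\end{proof}

\subsection{Geodesics with nearby terminal points}

Theorem~\ref{Thm:Main} is the case $D=0$ of the main theorem of this section.

\begin{theorem}\label{Thm:General}
For every $D\ge0$ there are $K$ and $C$ with the following property. Let $\g\colon[a,0]\to\T(S)$ and $\g'\colon[a',0]\to\T(S)$ be Thurston geodesics whose terminal points $Y$ and $Y'$ are $D$--close. If $t\in[a,0]$ and $d_S(X_t,Y)\le(X_a|X'_{a'})_Y-K$, then $t-D\ge\max\{a,a'\}$ and
\[
  \dth(X_{t-D},X'_t)\le C,\qquad\dth(X'_{t-D},X_t)\le C .
\]
\end{theorem}

\begin{proof}
In this proof the constants $O(1)$ depend on $D$ and $S$ but not on $K$, and $K$ is chosen large compared with all of them. We have $d_S(Y,Y')=O(1)$. By Theorem~\ref{Thm:Shadow} and the hyperbolicity of $\calC(S)$, there are a curve $\beta$ and times $s\in[a,0]$ and $s'\in[a',0]$ with
\[
  d_S(X_s,\beta)=O(1),\qquad d_S(X'_{s'},\beta)=O(1),\qquad d_S(\beta,Y)\ge(X_a|X'_{a'})_Y-1 .
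\]
Let $Z_\tau$ and $Z'_\tau$ be $\beta$--paths to $Y$ and $Y'$. Call a point \emph{far} if its shadow is at distance at least $K-O(1)$ from $\beta$.

Let $\tau\in[a,0]$ with $\tau\ge t-D$. Theorem~\ref{Thm:Shadow} gives $d_S(X_\tau,Y)\le d_S(X_t,Y)+O(1)$, so $X_\tau$ is far. Since $X_s$ is not far, we have $a\le s<t-D$. Proposition~\ref{Prop:Model}, applied to $\g|_{[s,0]}$, gives
\begin{equation}\label{Eqn:First}
  d_L(X_\tau,Z_\tau)=O(1)\qquad\text{for }\tau\in[t-D,0].
\end{equation}
These points $Z_\tau$ are therefore far. By Lemma~\ref{Lem:Terminal}, $\dth(Z_{\tau-D},Z'_\tau)=O(1)$ for $\tau\in[t,0]$. So $Z'_\tau$ is far for $\tau\in[t,0]$, and hence for $\tau\in[t-D,0]$. We may now apply Lemma~\ref{Lem:Terminal} with the two paths exchanged, and we have
\begin{equation}\label{Eqn:Second}
  \dth(Z_{t-D},Z'_t)=O(1),\qquad\dth(Z'_{t-D},Z_t)=O(1).
\end{equation}
Proposition~\ref{Prop:Model}, applied to $\g'|_{[s',0]}$, gives
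\begin{equation}\label{Eqn:Third}
  d_L(X'_\tau,Z'_\tau)=O(1)\qquad\text{for }\tau\in[s',0]\cap[t-D,0].
\end{equation}
Since $X'_{s'}$ is not far, it follows that $a'\le s'<t-D$. The theorem now follows from \eqref{Eqn:First}, \eqref{Eqn:Second}, \eqref{Eqn:Third} and the triangle inequality.
\end{proof}

\subsection{Nearly filling}

The hypothesis of the next statement is the nearly filling condition of \cite{LMRT}, up to the value of the threshold.

\begin{corollary}\label{Cor:Nearly}
There are universal constants $K$ and $C$ with the following property. Let $\g,\g'\colon[a,0]\to\T(S)$ be Thurston geodesics with the same endpoints. If every curve $\gamma$ with $d_S(X_a,\gamma)\le K$ crosses $\lambda_\g$, then $d_L(X_t,X'_t)\le C$ for all $t\in[a,0]$.
\end{corollary}

\begin{proof}
Let $\sigma$ be the multicurve of Theorem~\ref{Thm:Envelope} at time $t$. If $\sigma$ is empty, we are done. Otherwise a curve of $\sigma$ has bounded length on $X_t$ and does not cross $\lambda_\g$, so $d_S(X_a,X_t)\ge K-O(1)$. By Theorem~\ref{Thm:Shadow},
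\[
  d_S(X_t,X_0)\le d_S(X_a,X_0)-K+O(1)=(X_a|X_a)_{X_0}-K+O(1).
\]
If $K$ is large enough, Theorem~\ref{Thm:Main} applies.
\end{proof}

\section{Quasi-isometries}\label{Sec:QI}

Suppose that a curve has small length $\ell$. The ratio of the hyperbolic lengths of its dual and of the curve itself is about $\log(1/\ell)/\ell$. For square roots of extremal lengths, the ratio is about $1/\ell$. This discrepancy is visible in the estimate of Choi and Rafi for a single annulus \cite[\S3]{CR}. We remove it by pinching every short curve a little further.

\subsection{A change of lengths}

\begin{definition}[Companion]
Choose a pants decomposition whose curves have length at most $\ep_B$ on $X$. Replace each Fenchel--Nielsen length $\ell$ by $\ell/\Log(1/\ell)$, and keep each twist parameter, measured as a fraction of a full turn. The resulting point of $\T(S)$ is a \emph{companion} of $X$.
\end{definition}

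For $\alpha\in\mu_X$ and a curve $\gamma$, set
\[
  v_X(\alpha)=\sqrt{\frac{\ell_X(\balpha)}{\ell_X(\alpha)}},
  \qquad
  \|\gamma\|_X=\sum_{\alpha\in\mu_X}\I(\gamma,\alpha)\,v_X(\alpha).
\]
Then $v_X(\alpha)\,v_X(\balpha)=1$, and $v_X(\alpha)\gmul1$ if $\alpha$ is a pants curve.

\begin{lemma}\label{Lem:Bilinear}
For all curves $\beta$ and $\gamma$, we have $\I(\beta,\gamma)\lmul\|\beta\|_X\|\gamma\|_X$.
\end{lemma}

\begin{proof}
Let $P$ be the pants decomposition of $\mu_X$. Put $\beta$ and $\gamma$ in Dehn--Thurston position with respect to $P$, with the twisting numbers $t_\alpha$ normalized to be bounded on the dual curves. Then $|t_\alpha(\gamma)|\lmul\I(\gamma,\balpha)+\I(\gamma,P)$, and similarly for $\beta$ (see \cite[\S3]{Min2}). In a pair of pants, an arc of $\beta$ and an arc of $\gamma$ intersect a bounded number of times. In the annulus about $\alpha\in P$, the number of intersections is at most
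\[
  \I(\beta,\alpha)\,|t_\alpha(\gamma)|+|t_\alpha(\beta)|\,\I(\gamma,\alpha)+\I(\beta,\alpha)\I(\gamma,\alpha).
\]
Hence
\[
  \I(\beta,\gamma)\lmul\I(\beta,P)\I(\gamma,P)+\sum_{\alpha\in\mu_X}\I(\beta,\alpha)\I(\gamma,\balpha).
\]
By the two properties of $v_X$ noted above, each term is $\lmul\|\beta\|_X\|\gamma\|_X$.
\end{proof}

\begin{lemma}\label{Lem:Companion}
If $W$ is a companion of $X$, then $\sqrt{\Ext_W(\gamma)}\emul\|\gamma\|_X$ for every curve $\gamma$. Moreover, $\|\alpha\|_X\emul1/v_X(\alpha)$ for every $\alpha\in\mu_X$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{Eqn:Upper}
  \Ext_W(\alpha)\lmul\frac{\ell_X(\alpha)}{\ell_X(\balpha)}=\frac1{v_X(\alpha)^2}
  \qquad\text{for all }\alpha\in\mu_X .
\end{equation}
Fix $\ep_0$ so small that a curve of length less than $\ep_0$ crosses no curve of length at most $\ep_B$, and call such a curve on $X$ \emph{thin}. Thin curves are pants curves of $\mu_X$, and they also belong to the decomposition that defines $W$. Pairs of pants with boundary lengths in $[0,\ep_B]$, with the standard collars of the thin boundary curves removed, form a precompact family. So there is a homeomorphism $X\to W$, isotopic to the identity, that is uniformly bi-Lipschitz outside the collars of the thin curves and adds only bounded twisting inside them.

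If $\alpha\in\mu_X$ is neither thin nor dual to a thin curve, then it has bounded length on $X$ and avoids these collars. So it has bounded hyperbolic and extremal length on $W$, while $v_X(\alpha)\emul1$. If $\alpha$ is thin, then $\Ext_W(\alpha)\emul\ell_W(\alpha)\emul\ell_X(\alpha)/\ell_X(\balpha)$ by \eqref{Eqn:Dual}. On $W$, its dual $\balpha$ has bounded length outside the collar of $\alpha$ and bounded twisting inside it. Minsky's estimate \cite[Theorem 4.2]{Min2} shows that such a curve has extremal length comparable to $1/\ell_W(\alpha)$. This proves \eqref{Eqn:Upper}.

By \eqref{Eqn:Upper} and the inequality in \eqref{Eqn:KM}, we have $\|\gamma\|_X\lmul\sqrt{\Ext_W(\gamma)}$ for every curve $\gamma$. Apply this to the curves $\beta\in\mu_W$. With Theorem~\ref{Thm:Marking}, Lemma~\ref{Lem:Bilinear} and \eqref{Eqn:Dual}, it gives the opposite inequality:
\[
  \Ext_W(\gamma)\emul\sum_{\beta\in\mu_W}\I(\gamma,\beta)^2\Ext_W(\bbeta)
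  \lmul\|\gamma\|_X^2\sum_{\beta\in\mu_W}\Ext_W(\beta)\Ext_W(\bbeta)
  \lmul\|\gamma\|_X^2 .
\]
The last statement follows from \eqref{Eqn:Upper} and from $\|\alpha\|_X\ge\I(\alpha,\balpha)\,v_X(\balpha)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:QI}]
For each $X$ choose a companion $X^*$. By Lemma~\ref{Lem:Companion} and Kerckhoff's formula, any two companions of $X$ are at bounded Teichm\"uller distance. Being a companion is invariant under extended mapping classes, so $X\mapsto X^*$ is coarsely equivariant. The function $\ell\mapsto\ell/\Log(1/\ell)$ is a homeomorphism of $(0,\ep_B]$, so every point is a companion of some point. Hence $X\mapsto X^*$ is coarsely onto. It remains to prove the two inequalities.

Set $E=e^{\dT(X^*,Y^*)}$. By Lemma~\ref{Lem:Companion}, $E$ is comparable to $\sup_\gamma\|\gamma\|_Y/\|\gamma\|_X$, and also to $\sup_\gamma\|\gamma\|_X/\|\gamma\|_Y$. We claim that
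\begin{equation}\label{Eqn:E}
  E\emul\sum_{\alpha\in\mu_X}\sum_{\beta\in\mu_Y}\I(\alpha,\beta)\,v_X(\alpha)\,v_Y(\beta).
\end{equation}
The double sum equals $\sum_\alpha\|\alpha\|_Y\,v_X(\alpha)$, which is $\lmul E$ because $\|\alpha\|_X\emul1/v_X(\alpha)$. It also equals $\sum_\beta\|\beta\|_X\,v_Y(\beta)$, and by Lemma~\ref{Lem:Bilinear},
\[
  \|\gamma\|_Y=\sum_\beta\I(\gamma,\beta)\,v_Y(\beta)\lmul\|\gamma\|_X\sum_\beta\|\beta\|_X\,v_Y(\beta).
\]
This proves the claim. On the other hand, Theorem~\ref{Thm:Marking} gives
\begin{equation}\label{Eqn:Th}
  e^{\dth(X,Y)}\emul\max_{\alpha,\beta}\ \I(\alpha,\beta)\frac{\ell_Y(\bbeta)}{\ell_X(\alpha)},
  \qquad
  e^{\dth(Y,X)}\emul\max_{\alpha,\beta}\ \I(\alpha,\beta)\frac{\ell_X(\balpha)}{\ell_Y(\beta)},
\end{equation}
where $\alpha\in\mu_X$ and $\beta\in\mu_Y$. Each term of \eqref{Eqn:E} is the geometric mean of the two corresponding terms of \eqref{Eqn:Th}. Thus $E^2\lmul e^{\dth(X,Y)+\dth(Y,X)}$, which is the first inequality.

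For the second, we must show that each term $T=\I(\alpha,\beta)\,\ell_Y(\bbeta)/\ell_X(\alpha)$ satisfies $T\lmul E^2$. Set $w_X(\alpha)=\sqrt{\ell_X(\alpha)\,\ell_X(\balpha)}$, and define $w_Y(\beta)$ in the same way. Both are $\lmul1$ by \eqref{Eqn:Dual}. By \eqref{Eqn:E},
\begin{equation}\label{Eqn:T}
  T=\I(\alpha,\beta)\,v_X(\alpha)\,v_Y(\beta)\,\frac{w_Y(\beta)}{w_X(\alpha)}\lmul E\,\frac{w_Y(\beta)}{w_X(\alpha)} .
\end{equation}
Let $\alpha_0$ be the one of $\alpha,\balpha$ that is a pants curve of $\mu_X$.

{\bf Case (1)}: $\alpha_0$ is not a pants curve of $\mu_Y$. Then it crosses one, so $\|\alpha_0\|_Y\gmul1$. Hence
\[
  E\gmul v_X(\alpha_0)=\frac{\ell_X(\balpha_0)}{w_X(\alpha)}\gmul\frac1{w_X(\alpha)},
\]
and \eqref{Eqn:T} gives $T\lmul E^2$.

{\bf Case (2)}: $\alpha_0$ is a pants curve of $\mu_Y$, and $\beta$ is $\alpha_0$ or its dual in $\mu_Y$. Let $x$ and $y$ be the lengths of $\alpha_0$ on $X$ and $Y$. Then
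\[
  \frac{w_Y(\beta)^2}{w_X(\alpha)^2}\emul\frac{y\Log(1/y)}{x\Log(1/x)} .
\]
If $y\le x$, the right side is at most $1$. If $y\ge x$, it is at most
\[
  \frac{y\Log(1/x)}{x\Log(1/y)}\emul\frac{\|\alpha_0\|_Y^2}{\|\alpha_0\|_X^2}\lmul E^2 .
\]
Again \eqref{Eqn:T} gives $T\lmul E^2$.

{\bf Case (3)}: $\alpha_0$ is a pants curve of $\mu_Y$, and $\beta$ is disjoint and distinct from $\alpha_0$. Then $T=0$ unless $\alpha$ is the dual of $\alpha_0$ in $\mu_X$, in which case $\ell_X(\alpha)\gmul1$. In each pair of pants of $\mu_X$, the arcs of $\alpha$ end on $\alpha_0$ and those of $\beta$ do not, so two such arcs intersect at most twice. Thus $\I(\alpha,\beta)$ is bounded by a multiple of the intersection number of $\beta$ with the pants curves of $\mu_X$. It follows that
\[
  \I(\alpha,\beta)\lmul\|\beta\|_X\lmul E\,\|\beta\|_Y\emul E/v_Y(\beta),
\]
and therefore $T\lmul E\,\ell_Y(\bbeta)/v_Y(\beta)=E\,w_Y(\beta)\lmul E^2$.
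\end{proof}

\subsection{Rigidity}

We use the following theorem. The identification of the isometries of $\dT$ with mapping classes is due to Royden \cite{Roy} and Earle--Kra \cite{EK}. It fails for the twice-punctured torus, which is why that surface is excluded.

\begin{theorem}[{\cite[Theorem 1.1]{EMR2}, \cite{Bow}}]\label{Thm:EMR}
Let $\xi(S)\ge2$. Every quasi-isometry of $(\T(S),\dT)$ is at bounded distance from an isometry, with a bound that depends only on $S$ and the quasi-isometry constants. If $S$ is not the twice-punctured torus, then this isometry is induced by an extended mapping class.
\end{theorem}

The next lemma is a standard form of coarse invariance of domain; compare \cite{FS}.

\begin{lemma}\label{Lem:Onto}
Every quasi-isometric embedding $G$ of $(\T(S),\dT)$ into itself is coarsely onto, with a constant that depends only on $S$ and the constants of $G$.
\end{lemma}

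\begin{proof}
Triangulate $\T(S)\cong\RR^n$ by simplices of diameter at most $1$. Teichm\"uller balls are contractible. By induction over the skeleta, $G$ is therefore at bounded distance from a continuous map, so we may assume that $G$ is continuous. Let $N$ be the union of the closed simplices that intersect the image of $G$. The same induction gives a continuous coarse inverse $H\colon N\to\T(S)$. Both maps are proper. The map $H\circ G$ is at bounded distance from the identity, so it is properly homotopic to the identity along Teichm\"uller geodesics. Hence the identity of $H^n_c(\RR^n)\ne0$ factors through $H^n_c(N)$. The latter group vanishes if $N$ is a proper closed subcomplex. So $N=\T(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Rigid}]
The hypothesis for $\dth$ implies the one for $d_L$. By Theorem~\ref{Thm:QI}, there is a quasi-isometric embedding $G$ of $(\T(S),\dT)$ into itself such that $\dT\big(G(X^*),F(X)^*\big)$ is bounded. Here and below, all bounds depend only on $K$ and $S$. By Lemma~\ref{Lem:Onto} and Theorem~\ref{Thm:EMR}, the map $G$ is at bounded distance from an extended mapping class $\phi$. Since $\phi(X^*)$ is at bounded distance from $(\phi X)^*$, the distance $\dT\big(F(X)^*,(\phi X)^*\big)$ is bounded. By Theorem~\ref{Thm:QI} again, so is $d_L(F(X),\phi X)$.
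\end{proof}

\end{document}
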